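# Capacitated Matching and Bidirected Flow in Near-Quadratic Time via Warm Starts

Claude

*Autonomous unpublished manuscript*

## Abstract

Predicted dual solutions have been used to speed up bipartite matching, $b$-matching, shortest paths, degree-constrained subgraphs and flows. These problems and their non-bipartite versions are all cases of the *general matching problem* of Edmonds and Johnson: an integer program with $n$ equations, $m$ bounded variables, and columns of $\ell_1$ norm at most 2. We show the following.

1. When its columns are distinct, the general matching problem can be solved exactly in randomized $\tilde O(n^2)$ time, with polylogarithmic dependence on costs and capacities. The previous bound was $\tilde O(mn)$, which is cubic on dense inputs.
2. Hence minimum-cost capacitated $b$-matching, degree-constrained subgraph, bidirected flow, $T$-join and Chinese postman all take near-linear time on dense graphs.
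3. The algorithm is a sequence of warm starts that produces its own predictions. On dense inputs, learned predictions can improve on it by at most a polylogarithmic factor.

## 1 Introduction

A primal-dual algorithm should run faster when it starts from a good dual solution. Dinitz et al. [DIL+21] proved this for bipartite matching with learned duals. Chen, Silwal, Vakilian and Zhang [CSVZ22] improved their bounds and reached shortest paths, degree-constrained subgraphs and 0-1 flows.

These results are confined to bipartite structure, and the reductions for degree-constrained subgraphs and flows enlarge the graph polynomially. Moreover, minimum-cost flow already takes near-linear time on dense graphs without predictions [BLL+21]. The real room for improvement is where weights, capacities and odd cycles occur together. This leads to three questions:

1. Can one algorithm solve all of these problems, bipartite or not, without a loss from reductions?
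2. How can a dual that is only good in objective value be exploited quickly?
3. How much can learned predictions save?

### 1.1 Our Results

> *Can one algorithm solve all of these problems?*

**Theorem 1.1.** Let $A\in\mathbb Z^{n\times m}$ have distinct columns, each of $\ell_1$ norm at most 2. Let $b,c,l,u$ be integer vectors with entries of magnitude at most $W$. There is a randomized algorithm that, with high probability, solves
$$\min\{c\cdot x : Ax=b,\ l\le x\le u,\ x\in\mathbb Z^m\}$$
or reports infeasibility, in time $n^2\log^{O(1)}(nW)$.

This is the problem of [EJ70]. The table compares bounds on simple graphs with polynomially bounded data.

| Problem | Previous | Previous, $m=\Theta(n^2)$ | This paper |
|---|---|---|---|
| Capacitated $b$-matching, bidirected flow | $\tilde O(mn)$ [Ans87, Gab18] | $\tilde O(n^3)$ | $\tilde O(n^2)$ |
| Weighted $f$-factor | $\tilde O(mn^{2/3})$ [DHZ20] | $\tilde O(n^{8/3})$ | $\tilde O(n^2)$ |

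The standard reductions to ordinary matching create $\Omega(m)$ vertices. Even a quadratic matching algorithm would therefore give only $\tilde O(n^4)$ through them.

> *How can a dual that is only good in objective value be exploited?*

**Theorem 1.2 (Informal; see Theorems 3.1 and 4.1).** Given a predicted dual whose value is within $\Delta$ of optimal, in $\tilde O(n^2)$ time one can find a primal-dual pair that violates complementary slackness by at most $\Delta/2$ and the equations by only $\tilde O(1)$ units.

Section 5 turns this output into the next prediction.

> *How much can learned predictions save?*

An algorithm that is correct for every prediction must read $\Omega(n^2)$ costs of a dense instance. So predictions save at most a polylogarithmic factor there. Our bound is not strongly polynomial, and it gives no improvement when $m=O(n)$.

### 1.2 Related Work

**Learning-augmented graph algorithms.** The closest works are [DIL+21, CSVZ22]. Sakaue and Oki [SO22] give bounds linear in the $\ell_\infty$ error of the prediction. None of these treats odd-set constraints.

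**Classic graph algorithms.** Our search is based on that of Edmonds [Edm65], with blossoms as in [EJ70, Gab83, GK96, Gab18]. Starting from a rounded fractional optimum follows Anstee [Ans87]. Ordinary weighted matching takes $\tilde O(m\sqrt n)$ time [GT91, DPS18]. From [DPS18] we take two ideas: rebuilding small inherited blossoms locally, and postponing a few unmatched units with dummy edges.

**Recent fast algorithms.** Minimum-cost flow takes almost-linear time [CKL+22], and $n^{2+o(1)}$ time combinatorially [HJS26]. Without costs, skew-symmetric flow in simple graphs takes $n^{2+o(1)}$ time [LLZ26], and a preprint gives almost-linear time for matchings and $f$-factors [OAI26].

Charging updates to a logarithmic potential and locating them through expanders comes from interior-point methods [BLN+20]. Li [Li26] uses a related potential to find augmenting paths by sampling. Our cut sampler is a lazy form of dynamic expander decomposition [BBG+22]. The main new ingredients are the batch releases and depots of Section 3.

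### 1.3 Organization

Section 2 sets up notation. Section 3 gives the search, and Section 4 prepares a predicted dual for it. Section 5 gives the full algorithm, and Section 6 its applications. Proofs are in Appendices A–D.

## 2 Preliminaries

**Notation.** Let $N=\max(2,nW)$ for the original input. The notation $\tilde O$ hides powers of $\log N$. All numbers will have at most $\Lambda=O(\log^2N)$ bits (Appendix D), and $\lambda$ is a sufficiently large constant multiple of $\Lambda$. Each bad random event has probability $2^{-\Omega(\lambda)}$, and there are $2^{O(\Lambda)}$ of them. All statements assume that none occurs.

**Instances.** An *instance* is a feasible program $\min\{c\cdot x:Ax=b,\ x\in\{0,1\}^E\}$, with optimum OPT. Rows are *vertices* and columns are *edges*. Each column has one or two nonzero entries, equal to $\pm1$. An edge with one nonzero entry is a *ground edge*; its other end is at the *ground*, which is not a vertex.

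Identical edges are stored as one *bundle* with a multiplicity. At most four bundles join any two vertices. An instance is *trim* if it has $O(n^2)$ bundles in all.

To *flip* $e$ is to replace $x_e$ by $1-x_e$. An end of $e$ at $v$ belongs to the *port* $(v,s)$ if flipping $e$ changes $(Ax)_v$ by $s\in\{\pm1\}$. The ground is one more port.

We represent $b-Ax$ by $\|b-Ax\|_1$ *tokens*. A token is a fictitious ground edge of value 1, and flipping it removes it.

**Blossoms.** A *node* is a vertex or a blossom. Each end leaving a node lies on one of two *sides*.

- The sides of a vertex are its two ports.
- A blossom has one distinguished leaving end, its *base*, which may be a token. The base is on side $-$, and all other ends are on side $+$.

A trail is *proper* at a node if it enters and leaves on opposite sides.

A *blossom* $B$ is a union of at least two disjoint nodes, its *children*, joined by a cycle. The cycle is proper at every child except one, the *apex*. At the apex, both cycle ends lie on one side and the base of $B$ lies on the other. There is no token in $B$ other than possibly its base. It follows that an end leaving $B$ is the base of a blossom inside $B$ only if it is the base of $B$.

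Let $\delta(B)$ be the set of real edges leaving $B$. The *reference* $t^B$ equals $x$ on $\delta(B)$, except that the base edge is flipped. By parity, every feasible $x'$ satisfies
$$g_B(x'):=\sum_{e\in\delta(B)}|x'_e-t^B_e|\ \ge\ 1 .$$
The function $g_B$ is affine on $[0,1]^E$.

**Lemma 2.1 (Rebasing).** Let $f$ be a non-base end leaving $B$. There is a proper *route* from the base to $f$ along the cycle of $B$, which is either a path or the whole cycle. Flipping the base, $f$, and suitable cycle edges inside $B$ makes $f$ the base. This changes no reference and takes $O(|B|)$ flips.

To flip a proper trail means to flip its edges and rebase the blossoms it traverses.

**Duals and states.** A *dual* consists of a laminar family of blossoms with references, integers $y_v$, and integers $z_B\ge0$. Put
$$\mathcal L(x)=c\cdot x+y\cdot(b-Ax)+\sum_B z_B\,(1-g_B(x)).$$
The *value* of the dual is $\min_{x\in\{0,1\}^E}\mathcal L(x)\le \mathrm{OPT}$. Its *gap* is OPT minus its value. Its *height* is $\max_v\big(|y_v|+\sum_{B\ni v}z_B\big)$.

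A *state* is a vector $x$ together with a dual whose blossoms are blossoms for $x$. The *slack* $s(e)$ is the change in $\mathcal L$ when $e$ is flipped. The *defect* is
$$\sum_{e\text{ on a blossom cycle}}|s(e)|+\sum_{\text{other }e}\max(0,-s(e)).$$
Without tokens, $c\cdot x=\mathcal L(x)$. Then both the gap and $c\cdot x-\mathrm{OPT}$ are at most the defect.

A state is stored as a count for each bundle, together with its $O(n)$ base and cycle edges.

**Auxiliary vertices.** Two operations add a vertex $w$ with $b_w=0$ and give an equivalent instance.

- *Subdividing* an edge replaces it by two edges that $w$ forces to be equal. One of them has cost zero.
- *Attaching a pendant* replaces a token by a zero-cost edge of value 1 to $w$. The token moves to $w$, and the new edge is 0 in every feasible solution.

We choose $y_w$ so that the zero-cost edge has slack zero. Neither operation changes the gap or increases the height.

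**Lemma 2.2 (Cleanup).** In a state without tokens, we can delete a ground edge of value 0, delete a pendant, or undo a subdivision, provided the vertex removed has no further edges. The result is a state without tokens, and the defect, height and blossom sizes do not increase.

We use one algorithm as a black box.

**Fact 2.3.** For an instance with $m$ bundles, half-integral optimal primal and dual solutions of the linear relaxation can be found in $\tilde O(m+n^{1.5})$ time.

This is the minimum-cost flow bound of [BLL+21], applied to the standard double cover. Each vertex $v$ becomes $v^+,v^-$ with demands $b_v,-b_v$, and the ground is a single node. An edge with entries $s,s'$ at $u,v$ becomes arcs $u^{-s}\to v^{s'}$ and $v^{-s'}\to u^{s}$. Average the two flows, and halve the potential difference between $v^+$ and $v^-$. Potentials come from one negative-weight shortest path computation [BNW22].

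**Lemma 2.4.** A half-integral $\hat x$ can be rounded to an integral $x$ with $\|Ax-A\hat x\|_1\le n$, in time linear in the number of bundles.

## 3 Fast Search from a Good Dual

Edmonds' search removes tokens at a cost of $\tilde O(m)$ each. The next theorem removes a constant fraction of them in $\tilde O(n^2)$ total time, in exchange for a small defect.

**Theorem 3.1.** Take a trim instance and a state with gap at most $G$, defect $\delta$, and at most $k$ tokens, no two in one maximal node. Let $d\ge2$, $D\ge1$, $r\ge1$ be integers. For a sufficiently large constant $C_0$, put
$$P=C_0k\big(D\cdot\mathbf 1[d\le n]+n^3|E|\big),\qquad T=\frac{G+2\delta+2P}{r}.$$
In time $\tilde O(n^2+knd+n^2T/D)$ we can compute a state such that:

1. it has at most $r-1+\lfloor n/d\rfloor$ tokens, no two in one maximal node;
2. its defect is at most $\delta+P$, its gap is at most $G+2\delta+2P$, and its height has grown by at most $T$;
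3. each blossom has fewer than $d$ vertices or has the vertex set of an input blossom.

We will use $d\approx4n/k$, $r=k/4$ and $D\approx G/(k\lambda)$.

The idea is to inspect an edge only about as often as its slack changes by a constant factor. The potential $\sum_e\log(1+s(e))$ pays for this, provided it does not lose too much. Large losses occur when many edges into the same unreached ports become tighter together. We then *release* those ports: the search may reach them although their edges are not yet tight. Releases happen in large batches, and a tree path uses at most one edge from each batch, so it has little slack.

This argument fails if released edges enter blossoms, since a path could then use many edges of one batch. But a released port has many reached neighbors, so absorbing it exposes a large set that behaves like a blossom. We leave a token there and freeze the set as a *depot*. Depots are large and disjoint, so few tokens are lost to them.

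**Setup.** First change costs by a total of $\delta$ so that the defect is zero. Further changes are made below, and all are undone at the end. In this section and Appendix B, "node" means maximal node.

A *root* is a node that has a token and is not in a depot. Initially there are no depots. We repeat Algorithm 1 while there are at least $r$ roots.

The search grows a forest from all roots. Each forest node is entered by a tree edge or by its token. The entering side is *closed*, and the other side is *open*. Edges to children leave from the open side. A blossom is *outer* if side $+$ is open and *inner* if side $-$ is open. A port is open or closed according to its non-base ends. Ports outside the forest are neither.

**Pairs.** The at most $n$ base edges of nodes are monitored individually. All other edges leaving nodes are grouped into *pairs* according to their two ports. The slack $s$ of a pair is the least slack of its edges.

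A pair is *updated* when it appears, disappears, gains an edge or loses an edge. To *refresh* a pair with $s<2$, change its costs so that every slack in it rises by 2. Every update is followed by a refresh.

To *inspect* a pair, compute $s$ and assign the pair the *class* $\sigma$, the power of two with $\sigma\le s+1<2\sigma$. Pairs are inspected after each update or refresh, and at random as described in Appendix B.

An edge becomes *usable* for the rest of the search in any of three ways:

- it has the least slack in a pair whose slack drops below 2;
- it is a base edge with an open end and slack below 2;
- it is released.

**Marks.** An ordered pair $(p,q)$ is *losing* if $p$ is open and $q$ is not closed. For each port $q$ and class $\sigma\le D$ we keep a list of *marks*. These are edges into $q$ from distinct *tail* ports. The port $q$ is *$\sigma$-ready* if this list has $2d+1$ marks, and *ready* if it is $\sigma$-ready for some $\sigma$.

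A losing $(p,q)$ of class $\sigma\le D$ is *fresh* if $q$ is not $\sigma$-ready and has no class-$\sigma$ mark from $p$.

**Algorithm 1: Search.** Refresh all pairs with $s<2$. Clear the marks, releases and usable edges, and let the forest consist of the roots. Repeatedly apply the first applicable rule. Before any edge is flipped, change its cost so that its slack is zero.

1. **Augment.** A usable edge has an open end, and its other end is at the ground, in a depot, or open in another tree. Flip the resulting trail from the root's token to the ground or to a second token. Disband the depot, if one was used. Stop.
2. **Park.** A node $C$ has an open ready port. Call Park$(C)$.
3. **Shrink.** A usable edge has open ends at two nodes of one tree, closing a cycle $C$. If $C$ contains at least $d$ vertices or a ready port, call Park$(C)$. Otherwise set the slacks on $C$ to zero and make $C$ an outer blossom with $z=0$.
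4. **Grow.** A usable edge has an open end, and its other end is at a node outside the forest. Add that node as a child.
5. **Expand.** An inner blossom $B$, entered by the end $f$, has $z_B=0$.
   - If the route from its base to $f$ is a path, dissolve $B$ and put the reversed route in its place in the tree. The other children leave the forest.
   - If the route is the whole cycle, then $f$ and the base lie on the same side of the apex. Declare $f$ the base, which resets $t^B$ and makes $B$ outer.
6. **Release.** For some $\sigma$, at least $\sigma n/D$ ports are $\sigma$-ready and unreleased. Release them as one *batch*, making one class-$\sigma$ mark of each usable.
7. **Probe.** Sample pairs as in Appendix B. If a fresh $(p,q)$ is found, add its edge of least slack as a mark of $q$.
8. **Dual step.** For each forest node with open side $s$, add $s$ to $y_v$ if it is a vertex $v$, or to $z_B$ if it is a blossom $B$.

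**Park$(C)$.** If $C$ is a cycle, regard it as an outer blossom without forming one.

1. If $C$ has an open $\sigma$-ready port, take that port's class-$\sigma$ marks, discarding the base of $C$ if it is among them. Otherwise take no marks.
2. If one of these marks has its tail in another tree, augment through it and stop.
3. Otherwise let $S$ be the smallest subtree containing $C$ and the tails. Move the root's token to the top node of $S$: flip the tree path down to that node, and put a token in place of the path's last end.
4. Record $S$, with its tree edges, its marks and $C$, as a depot. Stop.

The proof of Theorem 3.1 is in Appendix B.

## 4 Rounding Predicted Duals

A good dual need not come with a good primal solution. With capacities, a vector that satisfies complementary slackness can have far more than $n$ tokens.

We allow each maximal blossom of a *predicted dual* to come with its own vector $x$ for which it is a blossom. These vectors may disagree on edges between maximal nodes. The *inner defect* is the total defect of edges inside maximal blossoms.

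**Theorem 4.1.** Take a trim instance and a predicted dual with gap at most $G$, where $G\ge n+|E|$. In $\tilde O(n^2)$ time we can add at most $3n$ auxiliary vertices and compute a state such that:

1. each maximal node has at most one token;
2. the gap is $O(G)$, and the defect is at most the inner defect plus $|E|$;
3. every blossom is a predicted blossom, and the height has grown by at most $G$.

The proof, in Appendix C, solves one linear relaxation in which the dual of each maximal node may move by about $G/n$.

## 5 Producing the Predictions

The blossoms left by Theorem 3.1 carry too much defect to be reused at a finer accuracy. They are small, however, so we can rebuild their interiors recursively. The result serves as the next prediction.

Let $K$ be a power of two in $[128\Lambda,256\Lambda)$.

**Algorithm 2: Solve$(I,\varepsilon)$.** The instance $I$ has $n$ vertices. The output is a state without tokens and with defect at most $\varepsilon$.

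1. **Trim.** Let $\gamma=\lfloor\varepsilon/(3|E|)\rfloor$. Round an optimal fractional solution to $x^0$ by Lemma 2.4. At each port, keep the $n+2$ ground edges that are cheapest to flip from $x^0$, and make flipping them more expensive by $\gamma$. Fix the other ground edges at their values in $x^0$.
2. **Start.** Take the zero dual. Let $\Delta$ be the least power of two that is at least $\max(\|c\|_1,\gamma)$. If $n<2K\Lambda$, apply Theorem 4.1 and go to step 4.
3. **Phases.** While $\Delta\ge\gamma/2$:
   - **(a) Predict.** Recompute the dual inside each maximal blossom by a recursive call with accuracy $\Delta/(8n)$ (Lemma D.2).
   - **(b) Round.** Apply Theorem 4.1. Let $n'$ be the resulting number of vertices.
   - **(c) Search.** For $k=2^{\lceil\log_2n'\rceil},\dots,2K,K$, apply Theorem 3.1 with $d=\lceil4n'/k\rceil$, $r=k/4$ and $D=\lfloor\Delta/(k\lambda)\rfloor$.
   - **(d) Postpone.** Move each remaining token to a new pendant, and replace it there by a *temporary* ground edge of value 1 and slack zero. Remove the auxiliary vertices from (b), except those that now carry such a pendant. Halve $\Delta$.
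4. **Finish.** Delete the temporary edges; those of value 1 become tokens. Apply Theorem 3.1 with $r=1$, $d$ one more than the number of vertices, and $D\ge T$. Remove all auxiliary vertices and undo step 1.

Appendix D analyzes Algorithm 2 and proves Theorem 1.1.

## 6 Reductions and Their Implications

**Corollary 6.1.** On simple graphs with $n$ vertices and integer data bounded by $W$, each of the following can be solved with high probability in time $n^2\log^{O(1)}(nW)$:

1. minimum-cost bidirected flow, and capacitated $b$-matching or degree-constrained subgraph with upper and lower degree bounds;
2. minimum-cost $T$-join, and the undirected Chinese postman problem;
3. shortest $s$–$t$ path in an undirected graph with negative edges but no negative cycle.

*Proof.* For (1), take the signed or unsigned incidence matrix, with a bounded slack variable in each row that has a degree range.

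For (2), write $\sum_{e\ni v}x_e-2a_v=\mathbf 1[v\in T]$ with $0\le x_e\le1$ and $0\le a_v\le n$. An optimal postman tour doubles a minimum $T$-join, where $T$ is the set of odd-degree vertices [EJ73].

For (3), a minimum $\{s,t\}$-join consists of an $s$–$t$ path and cycles of nonnegative cost. That path is therefore shortest. ∎

## A Omitted Details from Section 2

**Proof of Lemma 2.1.** Suppose $f$ leaves a child other than the apex. The two cycle ends at that child lie on opposite sides. Go around the cycle in the direction that arrives on the side opposite to $f$.

Suppose $f$ leaves the apex. Use the empty route if $f$ is opposite to the base. Otherwise the apex is a vertex, and we use the whole cycle.

Flip the base, the route and $f$, and recursively rebase the blossom children traversed. Each flipped end changes side. So the child at $f$ becomes the apex, and the cycle is proper elsewhere. The old base now agrees with the reference and $f$ differs from it, so the reference is unchanged. ∎

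**Proof of Lemma 2.2.** A ground or pendant edge lies inside no blossom. Before deleting it, dissolve all blossoms of which it is the base. These form a chain ending in a maximal blossom. No surviving cycle edge is affected, and the slacks of the other edges do not decrease.

Now let $w$ subdivide an edge $uv$ into $f$ and $f'$. Their ends at $w$ lie on opposite sides, so $w$ is not an apex.

If $w$ lies in no blossom, dissolve the blossoms that contain both $u$ and $v$ and have base $f$ or $f'$. This preserves $s(f)+s(f')$ and decreases no other slack. The merged edge has slack at least $s(f)+s(f')$.

If $w$ is a child of $B$, then $f$ and $f'$ are cycle edges. When $B$ has at least three children, merging them shortens the cycle and adds their slacks. Otherwise the other child is a blossom $B'$ with the same base. Remove $B$ and add $z_B$ to $z_{B'}$. The merged edge lies inside $B'$ and has slack at least $s(f)+s(f')$. ∎

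**Proof of Lemma 2.4.** Arrange that each bundle has at most one fractional edge. Decompose each connected component of fractional edges, with the ground included, into one closed trail or into open trails with distinct endpoints. Round along each trail so that consecutive errors cancel. The error at every vertex is then at most 1. ∎

## B Omitted Details from Section 3

### B.1 Correctness of Algorithm 1

We assume here that a pair is noticed as soon as its slack drops below 2. Section B.2 ensures this.

A dual step lowers the slack of an edge leaving a node by one for each open end, and raises it by one for each closed end. Edges inside nodes are unaffected.

**Claim B.1.** During a search, an open end stays open until its edge lies inside a node. An open port stays open.

*Proof.* Shrink leaves only the entering end of the apex closed, and that end was already closed. In an inner blossom only the base is open, and both cases of Expand keep that end open. ∎

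**Lemma B.2.** The algorithm maintains a state of defect zero for the modified costs.

*Proof.* In Shrink, the cycle is proper at every node except the top one. There both cycle ends are open and the entering end is closed, so the cycle is a blossom. Creating, dissolving or resetting a blossom with $z=0$ does not change $\mathcal L$. Only edges of slack zero are flipped.

At a dual step every inner blossom has $z\ge1$, since Expand does not apply. Suppose an edge of slack below 2 is about to lose slack. Then it is a usable base edge, or its pair has dropped below 2 since its last refresh and contains a usable edge. That usable edge has one end open and the other not closed. So Augment, Shrink or Grow applies, a contradiction. ∎

Put $\rho=D\cdot\mathbf 1[d\le n]+n^3$. If $d>n$, no port is ever ready and Park is never called.

**Lemma B.3.** Every path from a root in the forest has total slack $O(\rho)$.

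*Proof.* A blossom formed during a search is not expanded in that search. So a search has $O(n^2)$ updates, and refreshes add $O(n^2)$ to any one slack. By Claim B.1, nothing else raises the slack of a usable edge or a mark. Dual steps do not change the slack of tree edges.

A tree edge comes from a blossom cycle, from having slack below 2, or from a release. The first two kinds, and all refreshes, contribute $O(n^3)$ to a path.

The path has at most one released edge from each batch. Indeed, all tails of a batch are open ports before any of its edges is used, so their vertices stay in the forest from then on. After Grow adds an edge, the set of vertices below it gains only vertices from outside the forest. Thus no tail of the batch ever lies below an edge of the batch.

A class-$\sigma$ mark has slack at most $3\sigma$ when it is made, by (1) below. Its batch has at least $\sigma n/D$ ports. Each of the $2n+1$ ports is released at most once, so released edges contribute $O(D)$. ∎

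**Lemma B.4.** A depot has at least $d$ vertices. For every end leaving it, it contains a proper trail of slack $O(\rho)$ from its token to that end.

*Proof.* Either $C$ has at least $d$ vertices, or the retained marks have at least $2d$ distinct tail ports. This gives the size bound.

If $S=\{C\}$, then $C$ is an outer blossom or a cycle, because $d\ge2$. Lemma 2.1 gives the trail.

Otherwise, by Claim B.1, each retained mark that leaves $C$ has two open ends. It closes a cycle with the tree, and these cycles cover all nodes of $S$. Let the given end be at the node $X$.

- If the end is open, follow the tree from the top of $S$ to $X$.
- If it is closed, take one of the cycles through $X$ and follow the tree to that cycle's top. If $X$ is not the top, go around the cycle in the direction that arrives on the open side of $X$.
- If it is closed and $X$ is the top, go around the whole cycle. Here $X$ is a vertex: a blossom at the top is outer, and its only closed end is its base, which does not leave $S$.

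Pass through $C$ by Lemma 2.1. The trail uses edges from at most four root paths, one mark, and the usable edge that closed $C$. So its slack is $O(\rho)$.

While the depot exists, dual steps do not affect its edges, and refreshes add at most 2 to each. No trail enters it except the one that disbands it. ∎

**Proof of items 1–3 of Theorem 3.1.** Every search removes at least one root, so there are at most $k$ searches. Depots are disjoint and hold one token each, which gives item 1. Item 3 is immediate from the rules.

We bound the cost changes in one search.

- Refreshes contribute $O(n^2|E|)$.
- A cycle made into a blossom has no ready port, and hence no released edge. Such cycles contribute $O(n^3)$ in all.
- The final flip contributes $O(\rho)$, by Lemmas B.3 and B.4.

So all searches together change the costs by at most $P$ in $\ell_1$ norm.

A dual step raises the dual value by the number of roots, which is at least $r$. A cost change moves the dual value and OPT by at most its $\ell_1$ norm. By weak duality there are at most $T$ dual steps. Restoring the costs gives item 2. ∎

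### B.2 Runtime of Algorithm 1

**Lemma B.5 (Cut sampler).** Consider a graph with red and blue vertices, under adaptive edge insertions, edge deletions and recolorings. In amortized time $\tilde O(1)$ per operation, we can maintain an indexed list of *candidate* edge ends. The list contains exactly one end of every bichromatic edge. Its length is at most $\kappa=\tilde O(1)$ times the number of bichromatic edges.

*Proof.* Keep the edges in $h=O(\Lambda)$ levels, each divided into vertex-disjoint *pieces*. On the $t$-th insertion, let $2^i$ be the largest power of two dividing $t$. Merge the new edge and all levels below $i$ into one piece at level $i$, which is empty at that time.

The candidates of a piece are the ends at its color of smaller total degree. Search trees weighted by degree give indexed access. Each vertex is in at most $h$ pieces.

Let $\phi=1/(8h^2)$. Whenever a piece with candidates changes, sample $\lambda/\phi$ of them. If less than a $\phi/2$ fraction are bichromatic, *split* the piece. To do so, scan its candidates, move the monochromatic edges among them to a new piece at the same level, and delete and reinsert the bichromatic ones. Both resulting pieces are monochromatic.

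By Chernoff bounds, the true fraction is at most $\phi$ in a split piece and at least $\phi/4$ in a retained piece. So $\kappa=4/\phi$ suffices.

A split that scans $a$ candidates moves at least $a/4$ edges into a piece at most half as large. Between insertions, an edge visits at most $h$ levels and is moved at most $h$ times in each. Therefore $J$ insertions, including reinsertions, cause at most $4h^2J$ scans. They cause at most $4\phi h^2J=J/2$ reinsertions. Hence $J$ is at most twice the number of requested insertions. ∎

**Sampling.** Keep one sampler for each class. Every port $p$ has two copies $p^L$ and $p^R$. A pair $\{p,q\}$ gives the edges $p^Lq^R$ and $q^Lp^R$, one for each order.

Color $p^L$ red when $p$ is open, and $q^R$ red when $q$ is closed. Then $p^Lq^R$ is bichromatic in two cases: $(p,q)$ is losing, or it is *gaining*, meaning that $p$ is not open and $q$ is closed. A pair never has both a losing and a gaining order. A dual step changes its slack by its number of gaining orders minus its number of losing orders.

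After each dual step, inspect each candidate of class $\sigma$ independently with probability $\min(1,\lambda/\sigma)$. If $\sigma\le\lambda$, a pair is thus inspected whenever its slack changes. Otherwise it is inspected within any $\sigma/4$ steps that change its slack, except with probability $e^{-\lambda/4}$. Hence every pair satisfies
$$\sigma/2\le s+1\le3\sigma. \tag{1}$$
In particular, a pair whose slack drops below 2 has $\sigma\le8$ and is noticed at once.

Probe draws $100\kappa\lambda$ uniform candidates from each class $\sigma\le D$. Let $X_\sigma$ be the number of bichromatic edges of class $\sigma$. If Probe finds nothing, at most $X_\sigma/100$ of them are fresh.

Let $U$ be the total number of pair updates, including the initial $O(n^2)$.

**Lemma B.6.** Summed over all dual steps,
$$\sum_\sigma X_\sigma/\sigma=\tilde O(U+knd+n^2T/D).$$

*Proof.* Let $\Phi=\sum_{\text{pairs}}\ln(1+s)$. It is always $\tilde O(n^2)$. An update lowers it by $\tilde O(1)$ at most, and a refresh does not lower it.

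By (1), a gaining order raises $\Phi$ by at least $1/(5\sigma)$. A losing order has $s\ge2$, so it lowers $\Phi$ by at most $3/(s+1)\le6/\sigma$. Let $R_\sigma$ count the losing orders that are not fresh. There are at most $X_\sigma/100+R_\sigma$ losing orders. So a dual step changes $\Phi$ by at least
$$\sum_\sigma\frac{X_\sigma/8-7R_\sigma}{\sigma}.$$

It remains to bound the sum of $R_\sigma/\sigma$. A losing order $(p,q)$ can fail to be fresh for three reasons.

- *Its class exceeds $D$.* These orders contribute $O(n^2/D)$ per step.
- *The port $q$ is $\sigma$-ready.* At a dual step every released port is closed, since otherwise Augment, Park or Grow would apply. So $q$ is unreleased. There are fewer than $\sigma n/D$ such ports, each with at most $2n$ losing orders. They contribute $O(n^2/D)$ per class and step.
- *It has been marked in class $\sigma$.* Since $p$ stays open, the slack does not rise between updates. So the order is losing in class $\sigma$ for at most $3\sigma$ steps between updates. There are $\tilde O(knd)$ marks in all, so these orders contribute $\tilde O(knd+U)$. ∎

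**Proof of the time bound in Theorem 3.1.** Store each pair as a heap with an additive offset for refreshes. Store each dual variable, and each sum $\sum_{B\ni v}z_B$, as a value, a rate and a time stamp.

In one search, Shrink makes $O(nd)$ pairs internal and relabels $O(nd)$ vertices, because every new blossom has fewer than $d$ vertices. Expanding such a blossom later costs no more than forming it. Expanding all input blossoms costs $\tilde O(n^2)$. Flips and changes of base cause $O(n)$ further updates per search. Thus $U=O(n^2+knd)$.

The ends at a vertex change between open, closed and unlabeled $O(1)$ times per search, plus $O(1)$ times for each expanded blossom containing it. Over all searches this is $O(kd+n)$ per vertex. This bounds the recolorings by $\tilde O(n^2+knd)$. It also bounds the work of monitoring base edges, since only $O(n)$ edges are bases during a search.

Keep each usable edge at the port of its other end. Scan that port's list once when the port opens, and read one entry when it leaves the forest. Park and Augment take $\tilde O(n+d)$ time.

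Dual steps are performed in bulk until the next *event*. An event is an inspection, a base edge becoming usable, or an inner blossom reaching $z=0$. The next inspection in each class is found by drawing a geometric random variable [BF13], and the other events come from a priority queue. Colors, classes and marks do not change between events, so one unsuccessful probe covers the whole interval.

Each event and each mark costs $\tilde O(1)$ amortized time. By Lemmas B.5 and B.6 and a Chernoff bound, there are $\tilde O(n^2+knd+n^2T/D)$ inspections. ∎

## C Omitted Details from Section 4

**Proof of Theorem 4.1.** Let $h=\lceil G/n\rceil$. Repeatedly dissolve any maximal blossom with $z_B<h$. Since $g_B\ge0$, each dissolution lowers the dual value by less than $h$. There are fewer than $n$ blossoms, so the gap is now at most $G+nh\le2nh$.

Define the *residual* of a maximal node as $(b-Ax)_v$ for a vertex and $1-g_B(x)$ for a blossom. Let $V(x)$ be the sum of the absolute residuals. Solve
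$$\min_{x\in[0,1]^E}\ \mathcal L(x)+hV(x). \tag{2}$$

Edges inside maximal nodes do not affect $V$, so they separate from the rest of (2). Every other edge occurs in at most two residuals, with coefficients $\pm1$. Absolute values are expressed by sufficiently many ground edges of cost $h$. The references split the bundles into $O(n^2)$ groups. So Fact 2.3 gives a half-integral minimizer $\hat x$ in $\tilde O(n^2)$ time.

An integral optimum $x^*$ has zero vertex residuals and $g_B(x^*)\ge1$. Since $z_B\ge h$ for maximal $B$, the objective (2) at $x^*$ is at most OPT. Also $\mathcal L(\hat x)$ is at least the dual value. Hence $V(\hat x)\le2n$.

The dual solution of (2) changes the dual variable of each maximal node by at most $h$. It therefore keeps $z\ge0$. It does not lower the dual value, and $\hat x$ minimizes the new $\mathcal L$.

Round $\hat x$ on the edges leaving maximal nodes by Lemma 2.4, obtaining $x$ with $V(x)\le3n$. Fractional edges had coefficient zero in $\mathcal L$, so all these edges have nonnegative slack. Now round the duals to the nearest integers. These slacks stay at least $-1$, and the dual value falls by $O(n+|E|)$. Inside maximal blossoms, keep the predicted vectors; their slacks have not changed.

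It remains to make each maximal blossom $B$ a blossom for $x$.

- If $g_B(x)=0$, its base is a token.
- Otherwise rebase $B$ to one edge on which $x$ differs from $t^B$. Subdivide each of the other $g_B(x)-1$ such edges, and give the zero-cost half, placed at $B$, its reference value. This leaves one token on the new vertex.

Finally, move the tokens of each original vertex outside blossoms to separate pendants. At most $V(x)\le3n$ vertices were added. ∎

## D Omitted Details from Section 5

### D.1 Correctness of Algorithm 2

We argue by induction on $n$. We assume that every accuracy exceeds a sufficiently large fixed power of $N$. Section D.2 arranges this.

**Lemma D.1.** Step 1 produces a feasible trim instance. A state for it without tokens and with defect at most $\gamma$ gives such a state for $I$ with defect at most $\varepsilon$.

*Proof.* We have $\|b-Ax^0\|_1\le n$. For an optimal fractional dual $y^0$, the vector $x^0$ minimizes $c\cdot x+y^0\cdot(b-Ax)$ over the cube. So any set of flips from $x^0$ that preserves $Ax$ has nonnegative original cost.

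Let $x$ be feasible. At each vertex, match the ends of edges with $x_e\ne x^0_e$ that lie on opposite sides. At most $n$ ends remain unmatched. If more than $n$ ground edges differ, some resulting trail runs from the ground to the ground, and it can be undone.

So some feasible solution flips at most $n$ ground edges. They can be exchanged for the cheapest ones at the same ports. This proves feasibility.

In the trimmed instance, undoing such a trail saves at least $2\gamma$. A state with defect at most $\gamma$ therefore flips at most $n$ ground edges. At any port where edges were fixed, two kept edges are unflipped, and one of them is not a base. Its slack under the original costs is at least $-2\gamma$.

Restore the fixed edges as non-base edges. They are no cheaper to flip, so they also have slack at least $-2\gamma$. The total defect is at most $\gamma+2\gamma|E|\le\varepsilon$. ∎

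**Lemma D.2.** Suppose the current instance has at most $2n$ vertices, and its dual has gap at most $\Delta$ and height $Y$. One recursive call per maximal blossom gives a predicted dual with gap at most $9\Delta/8$, inner defect at most $\Delta/8$, and height at most $Y+3\Delta$. Its blossoms are subsets of old blossoms.

*Proof.* Split each edge $e$ between maximal nodes $X$ and $X'$ into two ground edges. Let $\alpha$ be the coefficient of $x_e$ in the terms of $\mathcal L$ that belong to vertices and blossoms within $X$. Give the half at $X$ cost $-\alpha$, and the half at $X'$ cost $c_e+\alpha$.

Each maximal node $X$ now has its own feasible instance $I_X$. The old dual restricts to $I_X$ with some value $\nu_X$, and $\sum_X\nu_X$ is the old value. Also $\sum_X\mathrm{OPT}(I_X)\le\mathrm{OPT}$. Hence
$$\nu_X\le\mathrm{OPT}(I_X)\le\nu_X+\Delta .$$

For each maximal blossom $X$, add two ground edges of cost $Y+2\Delta$ at every port of $I_X$. Their purpose is to control the height. They have slack at least $2\Delta$ under the old dual, so any solution using one costs at least $\nu_X+2\Delta$.

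Call Solve on this instance with accuracy $\Delta/(8n)$. The result uses none of the added edges. At each port, one of them is not a base and has slack at least $-\Delta$. This bounds the height by $Y+3\Delta$. Delete the added edges by Lemma 2.2. The resulting dual has value at least $\nu_X-\Delta/(8n)$.

Combine these at most $n$ duals, and keep $y$ on the other vertices. The combined $\mathcal L$ is the sum of the separate ones, with the two halves of each edge set equal. Its minimum is therefore at least the sum of their minima. ∎

**Lemma D.3.** Each phase starts with at most $2n$ vertices, gap at most $\Delta$, and blossoms of at most $32n/K$ vertices. It ends with a state without tokens and with defect at most $\Delta/2$.

*Proof.* The zero dual has gap at most $\|c\|_1$, so the first phase starts as claimed.

After (a) and (b) we have $n'\le8n$ vertices, at most $n'$ tokens, gap $O(\Delta)$, and defect at most $\Delta/8+|E|$.

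The call in (c) with parameter $k$ starts with at most $k$ tokens. It leaves fewer than $k/4+n'/d\le k/2$. Its new blossoms have fewer than $4n'/k\le32n/K$ vertices. It adds at most $C_0\Delta/\lambda+N^{O(1)}$ to the defect. There are at most $\Lambda$ calls, so the defect stays below $\Delta/2$ and the gap stays $\tilde O(\Delta)$.

Step (d) removes all tokens and does not raise the defect, by Lemma 2.2. So the gap of the resulting instance is at most $\Delta/2$. The step retains at most $2K$ new vertices. There are at most $\Lambda$ phases and $n\ge2K\Lambda$, so at most $n$ vertices are retained in all. ∎

Step 4 starts with defect at most $\gamma/2$ and $O(K\Lambda)$ tokens. This also holds when it is reached directly from step 2. A temporary edge is attached to a pendant, which lies in no blossom, so deleting it leaves a state.

Theorem 3.1 then removes every token. Since $d$ exceeds the number of vertices, it adds only $N^{O(1)}\le\gamma/2$ to the defect. Remove the auxiliary vertices in reverse order of creation by Lemma 2.2, and apply Lemma D.1. This proves that Algorithm 2 is correct.

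### D.2 Proof of Theorem 1.1

**Normal form.** Shift the lower bounds to zero, optimize zero columns directly, and replace each variable by a bundle. Replace a column $2se_v$, where $s=\pm1$, by the columns $se_v+e_w$ and $se_v-e_w$ for a new row $w$ with $b_w=0$. One of them carries the cost.

At each vertex add $|b_v|$ ground edges of cost $2\|c\|_1+1$ that can meet $b_v$ on their own. The result is an instance with $O(n)$ vertices and $N^{O(1)}$ edges. Its optimum uses an added edge exactly when the input is infeasible.

Multiply the costs by $Q=N^{C_1\lceil\log_2N\rceil}$ for a large constant $C_1$, and call Solve with $\varepsilon=Q-1$. The returned $x$ is feasible and costs less than $\mathrm{OPT}+Q$. So it is optimal.

**Sizes of numbers.** Vertex counts fall by a factor of at least $K/32\ge4$ per level of recursion. The depth is therefore $O(\log N)$, and $|E|$ remains $N^{O(1)}$. The accuracy falls by a factor $N^{O(1)}$ per level. So it stays above the required power of $N$ if $C_1$ is large.

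Let $\Delta_0$ be the first value of $\Delta$ in a call. By Lemma D.2 and Theorems 3.1 and 4.1, a phase adds at most $N^{O(1)}\Delta$ to the height. These increments decrease geometrically, so the height stays at most $N^{O(1)}\Delta_0$. The same bound follows for the gap and height in step 4, and for the costs passed to recursive calls. Thus magnitudes grow by a factor $N^{O(1)}$ per level, and $\Lambda=O(\log^2N)$ bits suffice.

**Runtime.** Step 1 takes time $\tilde O(n^2)$ plus time near-linear in the number of input bundles. Charge the latter to the parent call. The instances it creates in one phase have $O(n^2)$ bundles in total, because non-base edges of a bundle with the same value are split in the same way.

In step 3(c), $knd=O(n^2)$ and $T/D=\tilde O(1)$. In step 4, $k=\tilde O(1)$ and $T/D\le1$. So a call takes at most $Fn^2$ time outside its recursive calls, for some $F=\tilde O(1)$.

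Each of the at most $\Lambda$ phases recurses on disjoint sets of size at most $32n/K$ and total size at most $2n$. The squared sizes of all these sets sum to at most
$$\Lambda\cdot2n\cdot\frac{32n}{K}\le\frac{n^2}{2}.$$
By induction, the total time is at most $2Fn^2=n^2\log^{O(1)}(nW)$. ∎
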